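\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title{Stable minimal submanifolds and unstable minimal tori in convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p\geq4$ and $n\geq p+158$, we construct a closed convex hypersurface of $\R^{n+1}$ with positive curvature that contains a closed, embedded, strictly stable minimal submanifold of dimension $p$. Previously known examples were one-dimensional. If $n$ is allowed to grow, the submanifold can have any closed manifold as a Cartesian factor.

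In the opposite direction, we prove that every immersed minimal two-torus in a manifold of positive complex sectional curvature is unstable. This excludes stable two-tori from positively curved convex hypersurfaces, and it proves the Lawson--Simons conjecture for two-tori in every codimension.
\end{abstract}

2020 \emph{Mathematics Subject Classification.} Primary 53C42; Secondary 53C20, 52A20

\section{Introduction}

\subsection{Stable minimal submanifolds}

Can a stretched membrane grip a convex body? To make this precise, call a smooth closed convex hypersurface of Euclidean space with positive principal curvatures an \emph{ovaloid}. Call a closed minimal submanifold \emph{stable} if the second variation of its volume is positive on every nonzero normal field, and \emph{unstable} if it is negative on some normal field. We ask whether an ovaloid can contain a stable minimal submanifold.

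The classical answers are negative. J.\,L.~Synge \cite{Synge} excluded closed geodesics when the ovaloid has even dimension. J.~Simons \cite{Simons} excluded two-sided hypersurfaces, as well as all submanifolds of the round sphere. The latter result has been extended to ovaloids whose curvature is sufficiently pinched \cite{HowardWei,ShenXu,HuWei}. Stable examples in other positively curved spheres were found by W.~Ziller \cite{Ziller}, and examples of index zero and higher dimension by F.~Torralbo and F.~Urbano \cite{TU}. They lie in Berger spheres, which are not ovaloids.

H.\,Y.~Cheng \cite{Cheng} discovered that there are ovaloids with stable closed geodesics in every odd dimension $n\geq3$, and also constructed stable geodesic nets in ovaloids \cite{Cheng,ChengNets}. These examples come from billiard trajectories, which miss the codimension-two faces of a polytope and therefore meet no curvature. A submanifold of higher dimension cannot be expected to miss those faces. To our knowledge, no stable minimal submanifold of dimension greater than one was known in any ovaloid. We show that they exist in all dimensions from four on, and that their topology can be arbitrarily complicated.

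\begin{theorem}\label{thm:main}
Let $Z$ be any closed connected manifold, possibly a point, and let $p=\dim Z+4$. For every sufficiently large $n$, there is an ovaloid $M^n\subset\R^{n+1}$ containing an embedded stable minimal submanifold diffeomorphic to $\RP^3\times Z\times S^1$. When $Z$ is a point or a standard sphere, every $n\geq p+158$ is allowed.

Moreover, such a submanifold exists for every metric on $M^n$ that is sufficiently $C^\infty$-close to the induced one.
\end{theorem}

By a theorem of B.~White \cite{White}, these submanifolds minimize volume among homologous cycles in a neighbourhood. Ovaloids have positive curvature operator, so this condition does not exclude stable minimal submanifolds of any dimension $p\geq4$ from simply connected manifolds.

\subsection{Minimal tori}

The examples in Theorem~\ref{thm:main} are products with a circle. Our second result shows that no example of that shape exists in dimension two. It can be viewed as a version of Synge's theorem for tori, with no assumption on parity or orientability.

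\begin{theorem}\label{thm:tori}
Let $M$ be a Riemannian manifold of dimension at least $3$ with positive complex sectional curvature. Then every minimal immersion $T^2\to M$ is unstable.
\end{theorem}

\begin{corollary}\label{cor:tori}
Every immersed minimal two-torus is unstable in an ovaloid of dimension at least $3$, and in a manifold of dimension at least $3$ whose sectional curvature is positive and pointwise strictly $\frac14$-pinched.
\end{corollary}

H.\,B.~Lawson and Simons \cite{LS} conjectured that every closed minimal submanifold of a closed, simply connected, strictly $\frac14$-pinched manifold is unstable. Yu.\,A.~Aminov \cite{Aminov} proved this for two-spheres, and M.~Micallef and J.\,D.~Moore \cite{MM} treated two-spheres under positive isotropic curvature. Other results assume stronger pinching or a special ambient metric \cite{Howard,HuWei,FT}. For tori, A.~Fraser \cite{Fraser}, and Fraser and R.~Schoen \cite{FS}, showed that positive isotropic curvature makes sufficiently large covers unstable. Corollary~\ref{cor:tori} needs no cover, so it proves the conjecture for immersed two-tori.

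We do not settle the full conjecture. We also leave open whether an ovaloid can contain a stable minimal three-manifold, or a stable minimal surface that is non-orientable or has genus at least two.

\section{Summary of Key Ideas}

\subsection{Building the ovaloid around the submanifold}

We choose the submanifold $\Sigma\subset\R^{n+1}$ first. If $\Sigma$ is to be minimal in an ovaloid, then at each point its Euclidean mean curvature vector must be normal to a supporting hyperplane. When that holds, we wrap an ovaloid around $\Sigma$ and make it almost as flat across $\Sigma$ as convexity permits. The second variation is then almost equal to a quadratic form determined by $\Sigma$ alone.

For a curve this form is $\int|\nabla V|^2$. Any twisting of parallel transport that leaves no parallel normal field then gives stability, as in Cheng's twisted tubes. In higher dimensions the form also has negative terms.

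\subsection{Twisting with a short circle}

We take $\Sigma$ close to the product of a submanifold $Y$ and a very short closed curve. We split the mean curvature of $Y$ as a sum of supporting normal fields $h_i$, and place each $h_i$ at a different point of the curve. If the torsion at that point is large and points in a new direction $e_i$, then parallel transport around the curve turns $h_i$ towards $e_i$. This stabilizes the normal directions of $Y$.

The twisting also forces the ovaloid to curve in the new directions. On $\sum\alpha_ie_i$, the gain minus the loss is a positive multiple of
\begin{equation}\label{eq:obtuse}
\Big|\sum_i\alpha_ih_i\Big|^2-\sum_i\Big\langle h_i,\sum_jh_j\Big\rangle\alpha_i^2=-\sum_{i<j}\ip{h_i,h_j}(\alpha_i-\alpha_j)^2 .
\end{equation}
So we want a normal frame of supporting fields with pairwise obtuse angles. The six axes of the icosahedron give one on the Veronese embedding of $\RP^3$.

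\subsection{Removing the null directions}

The expression \eqref{eq:obtuse} vanishes when all the $\alpha_i$ are equal. We remove this null direction by making it rotate as it moves along $Y$. The gain and the loss from this rotation cancel to leading order. What remains is governed by $\int|\nabla X|^2-\Ric(X,X)$, the second variation of energy of the identity map \cite{Smith}. On the round $\RP^3$ this form is non-negative and vanishes only on Killing fields. A deformation that destroys the symmetry makes it positive, and leaves a small surplus. That surplus also pays for an arbitrary factor $Z$, provided that $Z$ is dilated enough.

\subsection{Organization of content}

Section~\ref{sec:def} fixes notation. Section~\ref{sec:criteria} reduces stability to an inequality on $Y$, and Section~\ref{sec:construction} verifies that inequality to prove Theorem~\ref{thm:main}. Section~\ref{sec:tori} proves Theorem~\ref{thm:tori} and does not depend on the two sections before it.

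\section{Definitions and Notation}\label{sec:def}

We write $\II$ for the second fundamental form of a submanifold, $H=\tr\II$ for its mean curvature vector, and $\nabla$ for the connection obtained by projecting ambient derivatives to the bundle in question. For a normal vector $h$, let $G_h=\ip{h,\II}$, so that $\tr G_h=\ip{h,H}$. The second variation of a closed minimal submanifold $\Sigma\subset M$ along a normal field $V$ is
\begin{equation}\label{eq:second}
Q_\Sigma(V)=\int_\Sigma|\nabla V|^2-|G_V|^2-\sum_i\ip{R(V,E_i)E_i,V},
\end{equation}
where the $E_i$ form an orthonormal tangent frame.

\begin{definition}
Let $Y\subset\R^m$ be a closed embedded submanifold. A smooth normal field $h$ is \emph{weakly supporting} if $\ip{h(y),y'-y}\geq0$ for all $y,y'\in Y$. It is \emph{supporting} if $\ip{h(y),y'-y}\geq c|y'-y|^2$ for some $c>0$.
\end{definition}

The \emph{height function} $y'\mapsto\ip{h(y),y'-y}$ always has a critical point at $y$, with Hessian $G_h$. Thus $h$ is supporting exactly when each height function has a unique, non-degenerate minimum at $y$. This property survives any change of the embedding and the normal field that moves the height functions by a uniformly $C^2$-small amount.

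For a positive semidefinite form $G$ and a covector $\omega$, let
\[
|\omega|_G^2=\sup_\xi\big(2\omega(\xi)-G(\xi,\xi)\big)\in[0,\infty].
\]
This equals $G^{-1}(\omega,\omega)$ when $G$ is positive definite. As a function of the pair $(G,\omega)$, it is subadditive and homogeneous of degree one. For vectors $a$ and $b$, define the skew map $(a\wedge b)V=\ip{b,V}a-\ip{a,V}b$.

Unlabelled norms $\|\cdot\|$ are $L^2$ norms. A quadratic form is \emph{coercive} if it is at least $c\|V\|^2$ for some $c>0$. On a closed manifold, a form $A(V)=\int|\nabla V|^2+U(V,V)$ with $U$ continuous is coercive if it is positive definite. We will also use the following \emph{penalization principle}. If $B\geq0$ is a bounded quadratic form on $W^{1,2}$ and $A$ is positive definite on $\ker B$, then $A+tB$ is coercive, uniformly for all large $t$. Otherwise there would be $t_k\to\infty$ and $\|V_k\|=1$ with $\limsup(A+t_kB)(V_k)\leq0$. A subsequence would converge weakly in $W^{1,2}$ and strongly in $L^2$ to a nonzero $V\in\ker B$ with $A(V)\leq0$.

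\section{Sufficient Conditions for Stability}\label{sec:criteria}

\subsection{Ovaloids through a given submanifold}

Suppose that $\Sigma\subset\R^{n+1}$ is closed and embedded, and that its mean curvature $H$ is supporting. Let $\mathcal N$ be the bundle of normal vectors orthogonal to $H$. For a section $V$ of $\mathcal N$, let $\omega_V=\ip{V,dH}$ and
\begin{equation}\label{eq:Q}
\mathcal Q(V)=\int_\Sigma|\nabla V|^2-|G_V|^2-|\omega_V|^2_{G_H}+\frac{|\omega_V|^2}{|H|^2}.
\end{equation}

\begin{proposition}\label{prop:wrap}
If $\mathcal Q$ is positive definite, then $\Sigma$ is a stable minimal submanifold of some ovaloid in $\R^{n+1}$.
\end{proposition}

We use a theorem of M.~Ghomi \cite{Ghomi}. It states that a smooth compact embedded submanifold of Euclidean space, possibly with boundary, lies in an ovaloid if each of its points is the unique minimum, and a non-degenerate critical point, of the restriction of some linear function.

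\begin{proof}
Let $\nu=H/|H|$ and $\delta>0$. Define a quadratic form on $\mathcal N$ by $b(\xi)=|\omega_\xi|^2_{G_H}/|H|+\delta|\xi|^2$. For small $\rho>0$, consider the embedded hypersurface
\[
M_0=\{x+\xi+\tfrac12b(\xi)\nu(x):x\in\Sigma,\ \xi\in\mathcal N_x,\ |\xi|\leq\rho\}.
\]
Along $\Sigma$ its unit normal is $\nu$, so $\Sigma$ is minimal in $M_0$. For $X\in T\Sigma$ and $\xi\in\mathcal N$, the second fundamental form $S$ of $M_0$ satisfies
\[
S(X,X)=G_H(X,X)/|H|,\qquad S(X,\xi)=-\omega_\xi(X)/|H|,\qquad S(\xi,\xi)=b(\xi).
\]
The first block is positive definite and its Schur complement is $\delta|\xi|^2$. Hence $S>0$. By the Gauss equation, the curvature term in \eqref{eq:second} is $|H|\,b(V)-|\omega_V|^2/|H|^2$. Therefore $Q_\Sigma(V)=\mathcal Q(V)-\delta\int|H||V|^2$, which is positive definite for small $\delta$.

Fix such a $\delta$ and shrink $\rho$. Then $M_0$ lies strictly on one side of each of its tangent hyperplanes, apart from the point of tangency. For nearby points this follows from $S>0$. For points a definite distance apart it follows by continuity, because $H$ is supporting. Ghomi's theorem now extends $M_0$ to an ovaloid.
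\end{proof}

\begin{lemma}\label{lem:support}
Every closed manifold $Z$ of dimension $k\geq1$ has an embedding in a Euclidean space whose mean curvature is supporting.
\end{lemma}

\begin{proof}
Embed $Z$ in a small cap of a unit sphere, so that $u=\ip{y,y'}>0$ for all $y,y'\in Z$. Let $H_0$ be its Euclidean mean curvature. Then $\ip{H_0(y),y}=-k$. Since $H_0$ is normal and $|y'-y|^2=2(1-u)$, there is a constant $C$ with $\ip{H_0(y),y'}\geq-k(1+C(1-u))$.

The embedding $\phi(y)=y^{\otimes N}$ multiplies the metric by $N$, so its mean curvature is $H=N^{-1}\Delta\phi$. For $N\geq C+2$,
\begin{align*}
\ip{H(y),\phi(y')-\phi(y)}&=(N-1)u^{N-2}|\nabla_yu|^2+u^{N-1}\ip{H_0(y),y'}+k\\
&\geq k-ku^{N-1}(1+C(1-u))\geq k(1-e^{-(1-u)}).
\end{align*}
This is at least a constant multiple of $|\phi(y')-\phi(y)|^2$.
\end{proof}

\subsection{Products with a short circle}

Let $Y\subset\R^m$ be closed and embedded, with supporting mean curvature $H_Y$ and normal bundle $NY$. Fix $s\geq1$ and let $E=NY\oplus\R^s$. For $V\in E$, the symbol $G_V$ refers to the $NY$-component of $V$.

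\begin{definition}
A \emph{contact} is a triple $(h,x,\theta)$, consisting of a weakly supporting normal field $h$, a smooth map $x:Y\to\R^s$, and a vector $\theta\in\R^s$, whose \emph{cost}
\[
\mathcal C(V)=(\tr G_h)\ip{\theta,V}^2+\big|\ip{V,\nabla(h+x)}\big|^2_{G_h}
\]
is a finite and continuous quadratic form on $E$.
\end{definition}

\begin{proposition}\label{prop:circle}
Let $(h_j,x_j,\theta_j)$ be finitely many contacts, with costs $\mathcal C_j$, such that $\sum h_j=H_Y$ and $\sum x_j=0$. Let $\Omega_0$ be a constant skew map of $\R^s$, and let $\Omega=\Omega_0+\sum(h_j+x_j)\wedge\theta_j$. Suppose that
\begin{equation}\label{eq:Q0}
\mathcal Q_0(V)=\int_Y|\nabla V|^2+|\Omega V|^2-|G_V|^2-\ip{H_Y,V}^2-\sum_j\mathcal C_j(V)
\end{equation}
is coercive on sections of $E$. Then $Y\times S^1$ embeds as a stable minimal submanifold of an ovaloid in $\R^{m+s+2}$.
\end{proposition}

\begin{proof}
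For constant $x$, the contacts $(0,x,\theta)$ and $(0,-x,0)$ have zero cost and together add $x\wedge\theta$ to $\Omega$. So we may assume that $\Omega_0=0$.

\emph{Step 1: the circle.} Start with the unit circle in the first factor of $\R^2\oplus\R^s$. Choose disjoint arcs $I_j$, one for each contact, and a further arc $I_0$. If $\theta_j\neq0$, add $\psi_j\theta_j/|\theta_j|$ to the parametrization, where $\psi_j$ is supported in $I_j$. Choose $\psi_j$ to be $C^2$-small, with a third derivative that takes large values of both signs.

Let $\gamma(t)$ be the resulting curve, parametrized by arc length, with tangent $\bt$, principal normal $\bn$ and curvature $\kappa$. It is $C^2$-close to the circle, so $\kappa\bn$ is supporting. The arc over $I_j$ lies in a three-dimensional subspace, and its torsion $\tau$ takes large values of both signs.

Let $B_t:\R^s\to\{\bt,\bn\}^\perp$ be the isometry that, over $I_j$, sends $\theta_j/|\theta_j|$ to the nearby unit binormal and fixes $\theta_j^\perp$. Elsewhere let $B_t$ be the identity. It is smooth and periodic. The Frenet equations give
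\begin{equation}\label{eq:frenet}
\bt'=\kappa\bn,\qquad\bn'=-\kappa\bt+\kappa B_t\theta(t),\qquad(B_tb)'=-\kappa\ip{\theta(t),b}\bn,
\end{equation}
where $\theta(t)=(\tau/\kappa)\theta_j/|\theta_j|$ on the modified arcs and $\theta(t)=0$ elsewhere. By the intermediate value theorem, $\theta(t_j)=\theta_j$ for some $t_j\in I_j$.

\emph{Step 2: distributing the contacts.} A bar will denote the mean over $t$. Choose smooth functions $\rho_j(t)\geq0$ supported near $t_j$ with $\bar\rho_j=1$. For small $\delta>0$, set
\[
h=\delta H_Y+(1-\delta)\sum\rho_jh_j,\qquad x=(1-\delta)\sum\rho_jx_j,\qquad a=h+x.
\]
Then $h(\cdot,t)$ is supporting, uniformly in $t$. Also $\bar h=H_Y$ and $\bar x=0$. Let $\Omega_t=a\wedge\theta(t)$ and
\[
U_t(V)=|G_V|^2+\ip{H_Y,V}^2+(\tr G_h)\ip{\theta(t),V}^2+|\ip{V,\nabla a}|^2_{G_h}.
\]
As $\delta\to0$ and the supports shrink, $\bar\Omega\to\Omega$ uniformly. By subadditivity and homogeneity, $\bar U(V)$ is at most the sum of the subtracted terms in \eqref{eq:Q0}, plus $o(1)|V|^2$. So we may fix $\delta$ and the $\rho_j$ such that
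\begin{equation}\label{eq:averaged}
\int_Y|\nabla V|^2+|\bar\Omega V|^2-\bar U(V)>0\qquad\text{for all }V\neq0.
\end{equation}

Since $\bar h=H_Y$, there is a smooth $W_1(y,t)\in N_yY$, periodic in $t$, with $\partial_t^2W_1=h-H_Y$. Similarly, there is a periodic $\xi(y,t)\in\R^s$ with $\partial_t\xi=x$. We claim that there is a smooth periodic $W_2(y,t)\in\R^{s+2}$ with
\[
\partial_tW_2=B_t\big(\xi+b(y)\big)+\mu(y,t)\bn,
\]
where $b(y)\in\R^s$ and $\mu(y,\cdot)$ is supported in $I_0$. We only need the right side to have mean zero. The means of $\mu\bn$ fill out $\R^2$, and the $\R^s$-component of $\bar B$ is close to the identity. So the linear map sending $(b,\mu)$ to the mean of $B_tb+\mu\bn$ is onto. A fixed right inverse gives a smooth choice.

Let $W=W_1+W_2$. Then $W_t$ is orthogonal to $\bt$ and to $TY$. Identify $E$ with $NY\oplus B_t(\R^s)$. Since $\mu\theta=0$, \eqref{eq:frenet} gives
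\begin{equation}\label{eq:force}
W_{tt}+H_Y\equiv a\pmod{\bt,\bn}.
\end{equation}

\emph{Step 3: the embedding.} For small $\varepsilon>0$, let $\Sigma\subset\R^m\oplus\R^{s+2}$ be the image of
\[
F(y,t)=y+\varepsilon\gamma(t)+\varepsilon^2W(y,t).
\]
We use the frame $\partial_0=\varepsilon^{-1}\partial_t$ and $\partial_i=\partial/\partial y^i$, where the $y^i$ are coordinates on $Y$. Error terms are uniform, along with their derivatives in $(y,t)$. We have
\begin{gather*}
\partial_0F=\bt+\varepsilon W_t,\qquad\partial_iF=\partial_iy+O(\varepsilon^2),\\
\partial_0^2F=\varepsilon^{-1}\kappa\bn+W_{tt},\qquad\partial_0\partial_iF=\varepsilon\partial_iW_t .
\end{gather*}
In this frame the induced metric $g$ differs from the product metric by $O(\varepsilon^2)$, so the Christoffel symbols differ by $O(\varepsilon)$. The mean curvature of $\Sigma$ is therefore
\begin{equation}\label{eq:H}
H=\varepsilon^{-1}\kappa\bn+W_{tt}+H_Y+O(\varepsilon).
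\end{equation}
As $\varepsilon\to0$, the height function of $H$ at $(y,t)$ converges in $C^2$, uniformly in $(y,t)$, to
\[
(y',t')\longmapsto\ip{h(y,t),y'-y}+\ip{\kappa\bn(t),\gamma(t')-\gamma(t)}.
\]
This function has a unique, non-degenerate minimum at $(y,t)$. So for small $\varepsilon$, $F$ is an embedding and $H$ is supporting.

\emph{Step 4: the form $\mathcal Q$.} The orthogonal projection $E\to\mathcal N$ is an isometry up to $O(\varepsilon^2)$. We identify the two bundles by its isometric part, which is
\[
V\longmapsto V-\varepsilon\ip{V,W_t}\bt-\varepsilon\kappa^{-1}\ip{V,a}\bn+O(\varepsilon^2).
\]
Take two sections $V,V'$ of $E$ that do not depend on $t$. By \eqref{eq:frenet}, the inner product of the $t$-derivative of the image of $V$ with the image of $V'$ is
\[
\varepsilon\big(\ip{\theta,V}\ip{a,V'}-\ip{a,V}\ip{\theta,V'}\big)+O(\varepsilon^2).
\]
So the connection of $\mathcal N$ is given by
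\begin{equation}\label{eq:connection}
\nabla_0^{\mathcal N}=\varepsilon^{-1}\partial_t+\Omega_t+O(\varepsilon),\qquad\nabla_i^{\mathcal N}=\nabla_i+O(\varepsilon),
\end{equation}
where the errors are operators of order zero.

Next let $|V|=1$. The $V$-component of the second fundamental form of $\Sigma$ has $ij$ block $G_V+O(\varepsilon)$, with $G_V$ computed on $Y$, and its $0i$ entries are $O(\varepsilon)$. It is trace-free because $V\perp H$. So its $00$ entry is $-\ip{H_Y,V}+O(\varepsilon)$, and its squared norm is $|G_V|^2+\ip{H_Y,V}^2+O(\varepsilon)$.

It remains to expand the last two terms of \eqref{eq:Q}, which nearly cancel. Write $G=G_H$ and $\omega=\omega_V$ for the quantities on $\Sigma$. From \eqref{eq:frenet}, \eqref{eq:force} and \eqref{eq:H},
\begin{gather*}
G_{00}=\varepsilon^{-2}(\kappa^2+O(\varepsilon)),\qquad G_{0i}=\kappa\,\partial_i\mu+O(\varepsilon),\qquad G_{ij}=(G_h)_{ij}+O(\varepsilon),\\
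\omega_0=\varepsilon^{-2}\big(\kappa^2\ip{\theta,V}+O(\varepsilon)\big),\qquad\omega_i=\ip{V,\nabla_ia}+O(\varepsilon).
\end{gather*}
Since $\theta=0$ on $I_0$, we have $G_{0i}\omega_0/G_{00}=O(\varepsilon)$. Taking Schur complements in $G$ and in $g$ gives
\begin{gather*}
|\omega|^2_G=\frac{\omega_0^2}{G_{00}}+|\ip{V,\nabla a}|^2_{G_h}+O(\varepsilon),\qquad|\omega|^2=\frac{\omega_0^2}{g_{00}}+O(1),\\
|H|^2=\tr_gG=\frac{G_{00}}{g_{00}}+\tr G_h+O(\varepsilon).
\end{gather*}
It follows that
\[
\frac{\omega_0^2}{G_{00}}-\frac{\omega_0^2}{g_{00}|H|^2}=\frac{\omega_0^2\,(\tr G_h+O(\varepsilon))}{G_{00}|H|^2}=(\tr G_h)\ip{\theta,V}^2+O(\varepsilon).
\]
Altogether, the integrand of $\mathcal Q(V)$ is $|\nabla^{\mathcal N}V|^2-U_t(V)+O(\varepsilon)|V|^2$.

\emph{Step 5: the limit.} Suppose that along a sequence $\varepsilon\to0$ there are fields with $\mathcal Q(V_\varepsilon)\leq0$ and $\int|V_\varepsilon|^2\,dy\,dt=1$. By \eqref{eq:connection}, $\|\nabla V_\varepsilon\|$ is bounded and $\|\partial_tV_\varepsilon\|=O(\varepsilon)$. So a subsequence converges, weakly in $W^{1,2}$ and strongly in $L^2$, to a nonzero $V$ that does not depend on $t$. Since $\partial_tV_\varepsilon$ has mean zero, Jensen's inequality gives
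\[
\overline{|\varepsilon^{-1}\partial_tV_\varepsilon+\Omega_tV_\varepsilon|^2}\geq\big|\overline{\Omega_tV_\varepsilon}\big|^2 .
\]
The right side converges to $|\bar\Omega V|^2$ in $L^1(Y)$. By lower semicontinuity, $V$ violates \eqref{eq:averaged}. Hence $\mathcal Q$ is positive definite for small $\varepsilon$, and Proposition~\ref{prop:wrap} applies.
\end{proof}

\section{Stable Minimal Submanifolds}\label{sec:construction}

\subsection{A deformed Veronese embedding}

\begin{proposition}\label{prop:veronese}
There is an embedding $f:\RP^3\to\R^9$, with image $P$, induced metric $g$ and mean curvature $H_P$, that has the following properties.
\begin{enumerate}
\item The normal bundle has a frame of supporting fields $h_1,\dots,h_6$ with $\sum h_i=H_P$ and $\ip{h_i,h_j}<0$ for $i\neq j$.
\item The map $h\mapsto G_h$ is an isomorphism from $NP$ to the bundle of symmetric bilinear forms. The normal field that it sends to $g$ is supporting.
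\item The form $J(X)=\int_P|\nabla X|^2-\Ric(X,X)$ on tangent fields is positive definite.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $\R^9$ with the trace-free symmetric $4\times4$ matrices, and let $f_0(x)=xx^T-\frac14I$ for $x\in S^3$. The induced metric $g_0$ is twice the standard one. So $\Ric=g_0$, the first nonzero eigenvalue of the Laplacian on $\RP^3$ is $4$, and the mean curvature is $H_0=-4f_0$. This field is supporting, and $G_{H_0}=4g_0$.

View $x$ as a unit quaternion. Let $u_1,\dots,u_6$ be unit imaginary quaternions along the six axes of a regular icosahedron. They satisfy $\ip{u_i,u_j}^2=\frac15$ for $i\neq j$, and $\sum u_iu_i^T$ is twice the identity of $\R^3$. Define normal fields
\[
a_i=(xu_i)(xu_i)^T-\tfrac14I .
\]
Then
\[
\ip{a_i,f_0(x')-f_0(x)}=\ip{xu_i,x'}^2\geq0,\qquad2\sum a_i=H_0 .
\]
Also $|a_i|^2=\frac34$, and $\ip{a_i,a_j}=-\frac1{20}$ for $i\neq j$. This Gram matrix is invertible, so the $a_i$ form a normal frame. For small $\delta>0$, the fields $h_i=2(1-\delta)a_i+\frac\delta6H_0$ satisfy (1). The forms $G_{a_i}=2\ip{xu_i,\cdot}^2$ on $x^\perp$ are independent, because their Gram matrix is proportional to the one with diagonal entries $1$ and other entries $\frac15$. So (2) holds too.

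Properties (1) and (2) persist for nearby embeddings. For (1), project the $h_i$ to the new normal bundle and correct their sum by a small field. It remains to arrange (3).

Regard $\RP^3$ as $SO(3)$. Let $\tau=\tau_L+\tau_R$, where $\tau_L$ is a left-invariant and $\tau_R$ a right-invariant trace-free symmetric $2$-tensor, each with three distinct eigenvalues. Both are divergence-free: in an invariant orthonormal frame $\ip{\nabla_{E_i}E_j,E_k}$ is totally antisymmetric, so its contraction with a symmetric tensor vanishes.

A Killing field has the form $K=K_L+K_R$, with $K_L$ left-invariant and $K_R$ right-invariant. Then $\mathcal L_K\tau=\mathcal L_{K_L}\tau_L+\mathcal L_{K_R}\tau_R$. If this sum vanishes, then both terms are bi-invariant and trace-free, hence zero. Since the eigenvalues are distinct, this forces $K=0$.

Let $h_\tau$ be the normal field with $G_{h_\tau}=\tau$, and let $f=f_0-\frac\eta2h_\tau$ for small $\eta>0$. Then $g=g_0+\eta\tau+O(\eta^2)$. At an Einstein metric, the linearized scalar curvature vanishes on trace-free, divergence-free tensors. Hence
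\begin{equation}\label{eq:small}
\Ric-g=O(\eta),\qquad d\Scal=O(\eta^2).
\end{equation}
Write any vector field as $X=K+X'$, where $K$ is $g_0$-Killing and $X'$ is $L^2$-orthogonal to the $g_0$-Killing fields. Then, in $L^2$,
\[
\mathcal L_Xg=\mathcal L_{X'}g_0+\eta\mathcal L_K\tau+O\big(\eta\|X'\|_{W^{1,2}}+\eta^2\|K\|\big).
\]
The first two terms are orthogonal for $g_0$, because $\mathcal L_K\tau$ is divergence-free. Korn's inequality bounds the first below by $c\|X'\|_{W^{1,2}}$, and the second has norm at least $c\eta\|K\|$. So for small $\eta$,
\begin{equation}\label{eq:korn}
\|\mathcal L_Xg\|\geq c'\eta\|X\|.
\end{equation}

Now use the metric $g$, and write $X=X_0+\nabla\phi$ with $\operatorname{div}X_0=0$ and $\int\phi=0$. The Bochner--Yano formulas give
\[
J(X)=\tfrac12\|\mathcal L_{X_0}g\|^2+\int\big((\Delta\phi)^2-2\Ric(\nabla\phi,\nabla\phi)\big)-4\int\Ric(X_0,\nabla\phi).
\]
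The first eigenvalue is close to $4$ and $2\Ric$ is close to $2g$, so the middle term is at least $\|\phi\|^2$. By the contracted Bianchi identity,
\[
\int\Ric(X_0,\nabla\phi)=-\tfrac12\int\phi\,\big(X_0(\Scal)+\ip{\Ric-g,\mathcal L_{X_0}g}\big).
\]
By \eqref{eq:small} and \eqref{eq:korn}, this is at most $C\eta\|\phi\|\|\mathcal L_{X_0}g\|$ in absolute value. Property (3) follows for small $\eta$.
\end{proof}

\subsection{The surplus}

Fix $\lambda>0$ with $J(X)\geq2\lambda\|X\|^2$, and let $A=G_{H_P}+\lambda g$. For $\Lambda>0$, let $\ell$ be the normal field on $P$ with
\[
G_\ell=g-\Lambda^{-2}A.
\]
By Proposition~\ref{prop:veronese}(2), $\ell$ is supporting when $\Lambda$ is large. For $\sigma>0$ and maps $z,w:P\to\R^9$ and $\alpha:P\to\R$, define
\begin{align*}
\mathcal A(z)&=\int_P|dz|^2+\Lambda^2|z|^2-\Lambda^2|\ip{z,df}|^2_{G_\ell},\\
\mathcal B(\alpha,w)&=\int_P|d\alpha|^2+|dw|^2+\Lambda^2|w-\sigma\alpha f|^2-\sigma^2(\tr G_\ell)\alpha^2 .
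\end{align*}

\begin{lemma}\label{lem:surplus}
For sufficiently large $\Lambda$, the form $\mathcal A$ is coercive. For each such $\Lambda$ and all sufficiently small $\sigma>0$, the form $\mathcal B$ is coercive.
\end{lemma}

\begin{proof}
Split $z$ into parts $z^\top$ and $z^\perp$ tangent and normal to $P$. Expanding $G_\ell^{-1}$ gives
\[
\mathcal A(z)=\int_P\big(|dz|^2-A(z^\top,z^\top)\big)+\Lambda^2\|z^\perp\|^2+O(\Lambda^{-2})\|z\|^2 .
\]
If $z$ is tangent, the Gauss equation gives $|dz|^2=|\nabla z|^2+G_{H_P}(z,z)-\Ric(z,z)$. The integral is then $J(z)-\lambda\|z\|^2\geq\lambda\|z\|^2$. The first claim follows from the penalization principle.

For the second claim, substitute $w=\sigma u$. Since $\tr G_\ell=3-\Lambda^{-2}(|H_P|^2+3\lambda)$,
\[
\sigma^{-2}\mathcal B=\sigma^{-2}\|d\alpha\|^2+\int_P|du|^2+\Lambda^2|u-\alpha f|^2-3\alpha^2+\frac{|H_P|^2+3\lambda}{\Lambda^2}\alpha^2 .
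\]
Suppose that $\alpha$ is constant, and write $u=\alpha f+u'$. Using $|df|^2=3$ and $\Delta f=H_P$, the right side becomes
\[
\int_P|du'|^2+\Big|\Lambda u'-\frac\alpha\Lambda H_P\Big|^2+\frac{3\lambda}{\Lambda^2}\alpha^2 .
\]
This vanishes only if $\alpha=0$ and $u=0$. Apply the penalization principle with the penalty $\|d\alpha\|^2$.
\end{proof}

\subsection{The construction of stable minimal submanifolds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:support}, embed $Z$ with supporting mean curvature $H_Z$. If $Z$ is a standard sphere, use the round hypersurface. If it is a point, embed it in $\R^0$.

For some $r\geq7$, choose normal fields $h_7,\dots,h_r$ on $Z$ that span every normal space. Some of them may be zero. Scale them down so that the fields $H_Z/(r-6)\pm h_a$ are supporting. Now dilate $Z$ by a factor $R$, and divide these fields by $R$. We keep the same names for the dilated objects, and let $Y=P\times Z$. Its mean curvature $H_P+H_Z$ is supporting.

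Let $j\geq0$ and $s=19r+2j$. Write a section of $E=NY\oplus\R^s$ as
\[
V=(v,v',\alpha,w_1,\dots,w_r,z_1,\dots,z_r,q).
\]
Here $v\in NP$, $v'\in NZ$, $\alpha\in\R^r$, $w_a,z_a\in\R^9$ and $q\in\R^{2j}$. Let $e_1,\dots,e_r$ be the standard basis of $\R^r$, and let $f_a$ be the map $f$ placed in the $z_a$ slot. Let $\Omega_0$ send $(w_a,z_a)$ to $(\Lambda z_a,-\Lambda w_a)$, act on $\R^{2j}$ by an orthogonal complex structure, and vanish on $\R^r$.

Fix $\Lambda$ so large that $\ell$ is supporting and $\mathcal A$ is coercive. Then fix $\beta>0$ so small that $h_1-r\beta^2\ell$ is supporting on $P$. For parameters $\sigma,c>0$, use the following contacts:
\[
\begin{array}{ll}
\big(h_1-r\beta^2\ell,\ 0,\ ce_1\big),&\\[4pt]
\big(h_i,\ 0,\ ce_i\big),&2\leq i\leq6,\\[4pt]
\big(\tfrac12\beta^2\ell,\ \pm\tfrac12\beta\Lambda f_a,\ ce_1\pm\sigma\beta^{-1}e_a\big),&1\leq a\leq r,\\[4pt]
\big(\tfrac12(H_Z/(r-6)\pm h_a),\ 0,\ \pm ce_a\big),&7\leq a\leq r.
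\end{array}
\]
Each of the last two lines gives two contacts for each $a$, one for each sign. Every contact depends on only one factor of $Y$, and its normal field is supporting on that factor. So its cost is finite and continuous. The normal fields sum to $H_Y$, and the second entries sum to zero.

Adding up the contacts gives
\[
\Omega=\Omega_0+\sum_{a=1}^r(ch_a+\sigma\Lambda f_a)\wedge e_a .
\]
Therefore
\begin{align*}
|\Omega V|^2={}&c^2\Big|\sum_{i\leq6}\alpha_ih_i\Big|^2+c^2\Big|\sum_{a\geq7}\alpha_ah_a\Big|^2+\sum_a\big(c\ip{h_a,v+v'}+\sigma\Lambda\ip{f,z_a}\big)^2\\
&+\Lambda^2\sum_a\big(|z_a|^2+|w_a-\sigma\alpha_af|^2\big)+|q|^2 .
\end{align*}
In the costs of the third line of contacts, the cross terms cancel between the two signs. So the subtracted terms in \eqref{eq:Q0} add up to at most
\begin{align*}
&c^2\sum_{i\leq6}\ip{h_i,H_P}\alpha_i^2+\sum_a\Big(\sigma^2(\tr G_\ell)\alpha_a^2+\Lambda^2|\ip{z_a,df}|^2_{G_\ell}\Big)\\
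&\qquad+C\big(|v|^2+R^{-2}|v'|^2\big)+Cc^2R^{-2}|\alpha|^2 .
\end{align*}
Here $C$ is independent of $\sigma$, $c$ and $R$, because each term coming from $Z$ scales like $R^{-2}$. The $h_a$ span the normal spaces, so there is a $c_0>0$, also independent of these parameters, with
\[
\sum_a\ip{h_a,v+v'}^2\geq2c_0\big(|v|^2+R^{-2}|v'|^2\big).
\]

By \eqref{eq:obtuse} and Proposition~\ref{prop:veronese}(1),
\[
\Big|\sum_{i\leq6}\alpha_ih_i\Big|^2\geq\sum_{i\leq6}\ip{h_i,H_P}\alpha_i^2 .
\]
Combine these estimates, using $(x+y)^2\geq\frac12x^2-y^2$. From $|\nabla V|^2$, keep only the derivatives of $\alpha$, $w_a$ and $z_a$ along $P$. We obtain
\begin{align*}
\mathcal Q_0(V)\geq{}&\int_Y(c_0c^2-C)\big(|v|^2+R^{-2}|v'|^2\big)+|q|^2\\
&+\sum_a\int_Z\Big(\mathcal A(z_a)-\sigma^2\Lambda^2\max|f|^2\,\|z_a\|^2_{L^2(P)}\Big)\\
&+\sum_a\int_Z\Big(\mathcal B(\alpha_a,w_a)-Cc^2R^{-2}\|\alpha_a\|^2_{L^2(P)}\Big).
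\end{align*}

We choose the remaining parameters in order. By Lemma~\ref{lem:surplus}, take $\sigma$ so small that $\mathcal B$ and the second line are coercive. Next take $c$ with $c_0c^2>C$. Finally take $R$ so large that the third line is coercive. Then $\mathcal Q_0$ is coercive. Proposition~\ref{prop:circle} gives an ovaloid containing an embedded stable minimal $P\times Z\times S^1$.

The codimension of this submanifold in the ovaloid is $6+\operatorname{rank}NZ+19r+2j$. We may increase $r$ by adding zero fields, so every sufficiently large codimension occurs. For a point, $r=7$ and $r=8$ give $139+2j$ and $158+2j$. For a sphere they give $140+2j$ and $159+2j$. In both cases every codimension from $158$ on is attained.

Finally, the Jacobi operator is positive and hence invertible. By the implicit function theorem, every nearby metric has a nearby minimal submanifold, which is again embedded and stable.
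\end{proof}

\section{Minimal Tori}\label{sec:tori}

Extend the metric and the curvature tensor of $M$ complex-linearly, and write $(\cdot,\cdot)$ for the resulting bilinear form. The manifold has \emph{positive complex sectional curvature} if
\[
\mathcal K(U,W)=(R(U,W)\overline W,\overline U)>0
\]
whenever $U,W\in TM\otimes\mathbb C$ are linearly independent.

We use the complex form of the second variation, due to Micallef \cite{Micallef} and Micallef--Moore \cite{MM}. On a torus the normal bundle may have no holomorphic section. The additional observation is that in this case the Cauchy--Riemann operator is invertible, and inverting it produces a holomorphic section of the full pull-back bundle.

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Parametrize the torus conformally by $F:\mathbb C/\Gamma\to M$, with coordinate $z=x+iy$. Let $N$ be its normal bundle in $M$, and let $\rho=(F_z,F_{\bar z})>0$. Conformality and minimality give $(F_z,F_z)=0$ and $\nabla_{\bar z}F_z=0$.

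Extend each real quadratic form to complex fields by summing its values on the real and imaginary parts. By \cite{MM}, the second variation of energy along a section $W$ of $F^*TM\otimes\mathbb C$ is
\begin{equation}\label{eq:MM}
Q_E(W)=4\int\big(|\nabla_{\bar z}W|^2-\mathcal K(W,F_z)\big)\,dx\,dy .
\end{equation}
For a normal field $\xi$, we have $Q_\Sigma(\xi)=Q_E(\xi)-2\int_\Sigma|(\nabla\xi)^\top|^2$. Hence
\begin{equation}\label{eq:area}
Q_\Sigma(\xi)=4\int\big(|\nabla^\perp_{\bar z}\xi|^2-|(\nabla_z\xi)^\top|^2-\mathcal K(\xi,F_z)\big)\,dx\,dy .
\end{equation}
If $\nabla^\perp_{\bar z}\xi=0$ for some nonzero section $\xi$ of $N\otimes\mathbb C$, then $Q_\Sigma(\xi)<0$ and we are done.

Otherwise $\nabla^\perp_{\bar z}$ is injective. The bundle $N\otimes\mathbb C$ has degree zero and the surface has genus one, so this operator has index zero by the Riemann--Roch theorem. It is therefore surjective, and we can solve
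\[
\nabla^\perp_{\bar z}\xi=-\rho^{-1}\II(F_{\bar z},F_{\bar z}).
\]
We have $\nabla_{\bar z}(\rho^{-1}F_{\bar z})=\rho^{-1}\II(F_{\bar z},F_{\bar z})$. Minimality gives $(\nabla_{\bar z}\xi,F_z)=0$, so
\[
(\nabla_{\bar z}\xi)^\top=-\rho^{-1}\big(\xi,\II(F_{\bar z},F_{\bar z})\big)F_z=(\xi,\nabla^\perp_{\bar z}\xi)F_z=\tfrac12\partial_{\bar z}(\xi,\xi)\,F_z .
\]
It follows that
\[
W=\rho^{-1}F_{\bar z}+\xi-\tfrac12(\xi,\xi)F_z
\]
satisfies $\nabla_{\bar z}W=0$. Since $(W,F_z)=1$, the field $W$ is nowhere a multiple of $F_z$. By \eqref{eq:MM}, $Q_E(W)<0$.

So the real or the imaginary part of $W$ decreases energy to second order. Area is at most energy, with equality at the conformal map $F$. The same variation therefore decreases area to second order, and $F$ is unstable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tori}]
Ovaloids and positively curved three-manifolds have positive curvature operator, which implies $\mathcal K>0$. In dimension at least four, strict pointwise $\frac14$-pinching also implies $\mathcal K>0$. We recall the standard argument (see \cite{Brendle}). Every complex two-plane has a basis $E_1+iaE_2$, $E_3+ibE_4$, with the $E_k$ orthonormal and $a,b\in[0,1]$. By Berger's inequality $|R_{1234}|\leq\frac23(K_{\max}-K_{\min})$, the value of $\mathcal K$ on this basis is at least
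\[
(1+a^2)(1+b^2)K_{\min}-\tfrac43ab\,(K_{\max}-K_{\min}).
\]
This is positive when $K_{\max}<4K_{\min}$. Now apply Theorem~\ref{thm:tori}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aminov} Yu.\,A.~Aminov, On the instability of a minimal surface in an $n$-dimensional Riemannian space of positive curvature, \emph{Math. USSR-Sb.} 29 (1976).

\bibitem{Brendle} S.~Brendle, \emph{Ricci Flow and the Sphere Theorem}, Graduate Studies in Mathematics 111, AMS, 2010.

\bibitem{Cheng} H.\,Y.~Cheng, Stable closed geodesics and stable figure eights in convex hypersurfaces, arXiv:2203.07166.

\bibitem{ChengNets} H.\,Y.~Cheng, Stable geodesic nets in convex hypersurfaces, preprint, 2021.

\bibitem{FT} G.~Franz and F.~Trinca, On the stability of minimal submanifolds in conformal spheres, \emph{J. Geom. Anal.} 33 (2023).

\bibitem{Fraser} A.~Fraser, Fundamental groups of manifolds with positive isotropic curvature, \emph{Ann. of Math.} 158 (2003), 345--354.

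\bibitem{FS} A.~Fraser and R.~Schoen, Stability and largeness for minimal tori in higher codimension, preprint, 2023.

\bibitem{Ghomi} M.~Ghomi, Strictly convex submanifolds and hypersurfaces of positive curvature, \emph{J. Differential Geom.} 57 (2001), 239--271.

\bibitem{Howard} R.~Howard, The nonexistence of stable submanifolds, varifolds, and harmonic maps in sufficiently pinched simply connected Riemannian manifolds, \emph{Michigan Math. J.} 32 (1985), 321--334.

\bibitem{HowardWei} R.~Howard and S.\,W.~Wei, On the existence and nonexistence of stable submanifolds and currents in positively curved manifolds and the topology of submanifolds in Euclidean spaces, in \emph{Geometry and Topology of Submanifolds and Currents}, Contemp. Math. 646, AMS, 2015.

\bibitem{HuWei} Z.-J.~Hu and G.-X.~Wei, On the nonexistence of stable minimal submanifolds and the Lawson--Simons conjecture, \emph{Colloq. Math.} 96 (2003), 213--223.

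\bibitem{LS} H.\,B.~Lawson and J.~Simons, On stable currents and their application to global problems in real and complex geometry, \emph{Ann. of Math.} 98 (1973), 427--450.

\bibitem{Micallef} M.~Micallef, Stable minimal surfaces in Euclidean space, \emph{J. Differential Geom.} 19 (1984), 57--84.

\bibitem{MM} M.~Micallef and J.\,D.~Moore, Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes, \emph{Ann. of Math.} 127 (1988), 199--227.

\bibitem{ShenXu} Y.-B.~Shen and H.-Q.~Xu, On the nonexistence of stable minimal submanifolds in positively pinched Riemannian manifolds, in \emph{Geometry and Topology of Submanifolds X}, World Scientific, 2000.

\bibitem{Simons} J.~Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968), 62--105.

\bibitem{Smith} R.\,T.~Smith, The second variation formula for harmonic mappings, \emph{Proc. Amer. Math. Soc.} 47 (1975), 229--236.

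\bibitem{Synge} J.\,L.~Synge, On the connectivity of spaces of positive curvature, \emph{Quart. J. Math.} 7 (1936), 316--320.

\bibitem{TU} F.~Torralbo and F.~Urbano, Index of compact minimal submanifolds of the Berger spheres, \emph{Calc. Var. Partial Differential Equations} 61 (2022).

\bibitem{White} B.~White, A strong minimax property of nondegenerate minimal submanifolds, \emph{J. Reine Angew. Math.} 457 (1994), 203--218.

\bibitem{Ziller} W.~Ziller, Closed geodesics on homogeneous spaces, \emph{Math. Z.} 152 (1976), 67--88.

\end{thebibliography}

\end{document}
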